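# The moduli space of curves of genus nine is rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space $\mathcal M_9$ is rational over $\mathbb Q$. Rationality of $\mathcal M_g$ was previously known only for $g\le 6$. We also prove that $\mathcal M_{9,n}$ is rational for $n\le 9$, and that the moduli space of prime Fano threefolds of genus 9 is rational. The main observation is that, in Mukai's model, the dual linear space of a general curve determines a canonical secant line of the Lagrangian Grassmannian.

## 1. Introduction

### Previous results

In 1915 Severi conjectured that $\mathcal M_g$ is rational, or at least unirational. This fails for $g\ge22$, by work of Harris–Mumford, Eisenbud–Harris and Farkas–Jensen–Payne. In the positive direction, $\mathcal M_g$ is unirational for $g\le14$ (Severi, Sernesi, Chang–Ran, Verra), rationally connected for $g=15$ (Bruno–Verra), and uniruled for $g=16$ (Farkas–Verra). See [Ve, FV] for this history.

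Rationality is known in far fewer cases:

| Genus | Proof of rationality |
|---|---|
| 2 | Igusa, 1960 [Ig] |
| 3 | Katsylo, 1996 [K2] |
| 4 | Shepherd-Barron, 1987 [S1] |
| 5 | Katsylo, 1991 [K1] |
| 6 | Shepherd-Barron, 1989 [S3] |

To my knowledge, no $\mathcal M_g$ with $g\ge7$ has been shown to be rational. The rationality results I know for the pointed spaces $\mathcal M_{g,n}$ also stop at genus 6 [CF, BCF]. For $n\le 9$, the unirationality of $\mathcal M_{9,n}$ follows from Mukai's work [M2].

### New results

**Theorem A.** *The moduli space $\mathcal M_9$ is rational over $\mathbb Q$, hence over every field of characteristic zero.*

**Theorem B.** *The moduli space of smooth complex prime Fano threefolds of genus 9 is rational.*

**Theorem C.** *The moduli space $\mathcal M_{9,n}$ is rational over $\mathbb Q$ for $1\le n\le9$.*

Theorem A follows from an explicit birational equivalence with a quotient by a finite group:
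$$\mathcal M_9\ \sim\ \big(\mathbb P^8\times \mathrm{Gr}(4,8)\big)\big/\big((\mathfrak S_4\times\mathfrak S_4)\rtimes\mathbb Z/2\big).$$

### The method

We work with dual linear spaces in Mukai's model, as do Hoff and Knutsen [HK, §6]. They replace a linear section of the Mukai variety $\mathrm{Gr}(2,6)$ by its dual linear space, and parametrize that space through secant spaces of the dual Grassmannian. This gives unirationality for several moduli spaces of special K3 surfaces of genus 8.

For a general curve of genus 9, the dual space is a $\mathbb P^4$ disjoint from the Mukai variety $X=\mathrm{LG}(3,6)\subset\mathbb P^{13}$. It nevertheless determines a secant line of $X$. The underlying 14-dimensional representation is symplectic, so a general 5-dimensional subspace has a one-dimensional radical. The resulting point of $\mathbb P^{13}$ lies on a unique secant line. Since no choice is involved, fixing this line gives a birational description of $\mathcal M_9$. The remaining data are two pencils of conics and a $4\times4$ matrix.

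Using the kernel of a skew form of odd size is in the spirit of Shepherd-Barron's "2-form trick" [S2]. We also use the standard slice method and no-name lemma [BK, CS]. The argument depends on the symplectic form and does not settle genus 7 or 8.

## 2. Two standard lemmas

Put $k=\mathbb Q$. Varieties are geometrically integral. All varieties, groups, representations and maps are defined over $k$, while statements about points and orbits refer to complex points. We write $\sim$ for birational equivalence over $k$. Projective spaces and Grassmannians parametrize subspaces.

If a linear algebraic group $G$ acts on $Y$, then $Y/G$ denotes a variety with function field $k(Y)^G$. By Rosenlicht's theorem, we may take it to be the geometric quotient of a dense invariant open subset.

**Lemma 1.** *Let $G'$ act on $Y'$ and $G$ on $Y$. Let $h:Y'\dashrightarrow Y$ be a rational map with $G\cdot h(Y')$ dense in $Y$. Suppose that, on a dense open subset of $Y'$, two points lie in one $G'$-orbit if and only if their images lie in one $G$-orbit. Then $Y'/G'\sim Y/G$.*

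*Proof.* The image of $h$ meets every dense invariant open subset of $Y$. So $h$ induces a map $Y'/G'\dashrightarrow Y/G$, which is dominant and generically injective. In characteristic zero such a map is birational. ∎

We call the following special case *slicing*. Let $\pi:Y\to T$ be a dominant equivariant morphism, and let $z\in T(k)$ have dense orbit and geometrically irreducible fibre. Then $Y/G\sim\pi^{-1}(z)/G_z$.

**Lemma 2 (no-name lemma).** *Let $G$ act generically freely on $Y$; for finite $G$ this means faithfully. Let $\mathcal N$ be a $G$-linearized vector bundle of rank $d$ on $Y$. Then $\mathcal N$ has a basis of invariant sections over a dense invariant open subset. In particular,*
$$\mathcal N/G\sim (Y/G)\times\mathbb A^d,\qquad \mathrm{Gr}(m,\mathcal N)/G\sim (Y/G)\times\mathbb A^{m(d-m)}.$$

*Proof.* After shrinking $Y$, the map $Y\to Y/G$ is a $G$-torsor. The bundle descends to $Y/G$, where it is trivial on a dense open subset. ∎

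## 3. Mukai's model and the canonical secant line

### 3.1. The model

Let $E=k^3$ have basis $e_1,e_2,e_3$ and dual basis $f_1,f_2,f_3$. Give $V=E\oplus E^*$ the symplectic form $\omega$ for which $E$ and $E^*$ are Lagrangian and $\omega(e_i,f_j)=\delta_{ij}$. Put
$$G=\mathrm{GSp}(V)/\mathbb G_m,\qquad W=\ker\Big(\textstyle\bigwedge^3V\xrightarrow{\ \omega\ }V\Big).$$
The group $G$ has dimension 21. The space $W$ is an irreducible representation of $\mathrm{Sp}(V)$ of dimension 14. Let $X=\mathrm{LG}(3,V)\subset\mathbb P(W)$.

We use the following two theorems, stated over $\mathbb C$.

* **Curves** (Mukai [M2, Theorems A and B]). A transversal intersection $X\cap\mathbb P(L)$ with $L\in\mathrm{Gr}(9,W)$ is a canonical curve of genus 9. Every smooth curve of genus 9 without a $g^1_5$ arises in this way, and determines $L$ up to the action of $G$.
* **Threefolds** (Mukai [M1]; see [BKM, Theorem 1.1] for a complete proof). The smooth prime Fano threefolds of genus 9 are the transversal intersections $X\cap\mathbb P(L)$ with $L\in\mathrm{Gr}(11,W)$. The threefold determines $L$ up to the action of $G$.

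Put $e=e_1\wedge e_2\wedge e_3$ and $f=f_1\wedge f_2\wedge f_3$. Define a skew form $\Omega$ on $W$ by
$$\alpha\wedge\beta=\Omega(\alpha,\beta)\,e\wedge f.$$
It is preserved by $\mathrm{Sp}(V)$, and by $\mathrm{GSp}(V)$ up to scalars. It is nondegenerate, because $W$ is irreducible and $\Omega(e,f)=1$. So the passage to the dual space $L\mapsto L^\perp$ is a $G$-equivariant isomorphism of Grassmannians.

A general curve of genus 9 has no $g^1_5$, and the moduli map $\mathrm{Gr}(9,W)\dashrightarrow\mathcal M_9$ is defined over $k$. Lemma 1 therefore gives
$$\mathcal M_9\sim\mathrm{Gr}(5,W)/G. \tag{1}$$
Likewise, the moduli space in Theorem B is birational over $\mathbb C$ to $\mathrm{Gr}(3,W)/G$.

We treat both cases together by studying $\mathrm{Gr}(m+1,W)/G$ for $m\in\{2,4\}$. Theorem A needs only $m=4$.

### 3.2. Coordinates

Let $S$ be the space of symmetric $3\times3$ matrices. Identify $\bigwedge^2E^*$ with $E$ by $f_2\wedge f_3\mapsto e_1$ and its cyclic permutations. The contraction $E\otimes\bigwedge^2E^*\to E^*$ then becomes antisymmetrization on $E\otimes E$, up to sign. Hence
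$$W\cap\big(E\otimes\textstyle\bigwedge^2E^*\big)=\mathrm{Sym}^2E\cong S.$$
Interchanging the $e_i$ and $f_i$ identifies $W\cap(E^*\otimes\bigwedge^2E)$ with $\mathrm{Sym}^2E^*\cong S$. Thus
$$W=kf\oplus\mathrm{Sym}^2E\oplus\mathrm{Sym}^2E^*\oplus ke.$$
We write its elements as $(u,a,b,v)$, with $a,b\in S$.

Let $g\in\mathrm{SL}_3$ act on $V$ as $(g,g^{-\mathsf T})$. Let $\sigma$ be the involution $e_i\leftrightarrow f_i$, a symplectic similitude with multiplier $-1$. These act on $W$ by
$$g(u,a,b,v)=(u,\ gag^{\mathsf T},\ g^{-\mathsf T}bg^{-1},\ v),\qquad \sigma(u,a,b,v)=(v,b,a,u). \tag{2}$$
The group $H=\mathrm{SL}_3\rtimes\langle\sigma\rangle\subset \mathrm{GSp}(V)$ contains no nontrivial scalar, so it embeds in $G$. It fixes $w=e+f$ and preserves
$$N=\{(0,a,b,0)\}=S\oplus S.$$

The next lemma is classical; see [IR] for the orbits in $\mathbb P(W)$. We include a proof because we need the exact stabilizer.

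**Lemma 3.** *The stabilizer of $[w]\in\mathbb P(W)$ in $G$ is $H$, and the orbit of $[w]$ is dense.*

*Proof.* For $\xi\in V^*$, the bivector $\iota_\xi w=\iota_\xi e+\iota_\xi f$ has rank at most 2 exactly when $\xi$ vanishes on $E$ or on $E^*$. So $[w]$ determines the unordered pair $\{E,E^*\}$. This is the pair of points of $X$ on the secant line through $[w]$.

Suppose $\gamma\in\mathrm{GSp}(V)$ fixes $[w]$. After composing with $\sigma$ if necessary, we have $\gamma=(g,\mu g^{-\mathsf T})$ with $g\in\mathrm{GL}_3$. The condition $\gamma[w]=[w]$ reads $(\det g)^2=\mu^3$. For $c=\mu/\det g$, this gives $c^2\mu=1$ and $\det(cg)=1$. Hence $c\gamma\in\mathrm{SL}_3\subset H$.

The orbit therefore has dimension $21-8=13=\dim\mathbb P(W)$. ∎

**Proposition 4.** *For $m\in\{2,4\}$, we have $\mathrm{Gr}(m+1,W)/G\sim\mathrm{Gr}(m,N)/H$.*

*Proof.* Consider
$$\mathcal I=\{([x],U)\in\mathbb P(W)\times\mathrm{Gr}(m+1,W):\ x\in U\subset x^\perp\}.$$
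This is a Grassmann bundle over $\mathbb P(W)$ with fibre $\mathrm{Gr}(m,x^\perp/\langle x\rangle)$. In particular it is irreducible.

The fibre of $\mathcal I$ over $U$ is $\mathbb P(U\cap U^\perp)$. Since $m+1$ is odd, the form $\Omega|_U$ has rank $m$ for general $U$, and this fibre is then one point. So $\mathcal I\to\mathrm{Gr}(m+1,W)$ is birational and $G$-equivariant.

Now slice $\mathcal I\to\mathbb P(W)$ at $[w]$, using Lemma 3. As a representation of $H$ we have $w^\perp=kw\oplus N$. Hence the fibre is $\mathrm{Gr}(m,N)$. ∎

## 4. Reduction to a finite group

### 4.1. Frames and pencils of conics

A *frame* is a $3\times4$ matrix $p$ of rank 3 whose columns $p_1,\dots,p_4$ sum to zero. Any three columns of a frame are independent, and $\mathrm{GL}_3$ acts simply transitively on the variety $\mathrm{Fr}$ of frames. Four ordered points of $\mathbb P^2$, no three collinear, are represented by a frame that is unique up to a common scalar.

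Let $\mathfrak S_4$ act on frames by $(\alpha p)_i=p_{\alpha^{-1}(i)}$. The function $\delta(p)=\det(p_1,p_2,p_3)$ satisfies $\delta(\alpha p)=\operatorname{sgn}(\alpha)\delta(p)$.

We define an $m$-dimensional representation $D$ of $\mathfrak S_4$, and for each frame $p$ a linear map $\phi_p:D\to S$.

* If $m=4$, let $D=k^4$ be the permutation representation, and put
$$\phi_p(x)=\sum_{i=1}^4x_i\,p_ip_i^{\mathsf T}.$$
* If $m=2$, let $D$ be the sum-zero subspace of the permutation representation on the three partitions $ij|hl$ of $\{1,2,3,4\}$ into pairs. Put
$$\phi_p(x)=\sum_{ij|hl}x_{ij|hl}\,(p_i+p_j)(p_i+p_j)^{\mathsf T}.$$
This is well defined because $p_i+p_j=-(p_h+p_l)$.

In both cases $\det D=\operatorname{sgn}$, and for $g\in \mathrm{GL}_3$ and $\alpha\in\mathfrak S_4$ we have
$$\phi_{gp}(x)=g\,\phi_p(x)\,g^{\mathsf T},\qquad \phi_{\alpha p}=\phi_p\circ\alpha^{-1}. \tag{3}$$

**Lemma 5.** *Each $\phi_p$ is injective. The map $\mathrm{Fr}\to\mathrm{Gr}(m,S)$, $p\mapsto\operatorname{im}\phi_p$, is dominant, and its nonempty fibres are the orbits of $\mathbb G_m\times\mathfrak S_4$.*

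*Proof.* Four points of $\mathbb P^2$, no three collinear, impose independent conditions on conics. They are the base locus of the resulting pencil, and a general pencil of conics arises in this way.

For $m=4$, the space $\operatorname{im}\phi_p$ is the annihilator of the pencil through the points $[p_i]$. The lemma follows in this case.

For $m=2$, the vectors $p_1+p_2$, $p_1+p_3$, $p_1+p_4$ are independent, so $\phi_p$ is injective. Define the dual frame $\xi$ by $p_i^{\mathsf T}\xi_j=4\delta_{ij}-1$. The map $p\mapsto\xi$ is an $\mathfrak S_4$-equivariant involution of $\mathrm{Fr}$ which inverts scalars. For $i\ne j$ and every $l$, we have $(p_i+p_j)^{\mathsf T}\xi_l=\pm2$. Since the coordinates of $x\in D$ sum to zero, $\operatorname{im}\phi_p$ is the pencil through the points $[\xi_l]$. The lemma follows again. ∎

### 4.2. The finite quotient

Let
$$\Gamma=(\mathfrak S_4\times\mathfrak S_4)\rtimes\langle\sigma\rangle,$$
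where $\sigma$ exchanges the factors. Let $R\subset k^4$ be the sum-zero representation of $\mathfrak S_4$. We use two representations of $\Gamma$.

* The first is $Z=R\otimes R$, the 9-dimensional space of $4\times4$ matrices with zero row and column sums. The two copies of $\mathfrak S_4$ permute rows and columns respectively, and $\sigma$ transposes.
* The second is $D'\oplus D'$, where $D'=D\otimes\operatorname{sgn}$. The two copies of $\mathfrak S_4$ act on the respective summands, and $\sigma$ exchanges the summands.

**Proposition 6.** *For $m\in\{2,4\}$,*
$$\mathrm{Gr}(m,N)/H\ \sim\ \big(\mathbb P(Z)\times\mathrm{Gr}(m,D'\oplus D')\big)/\Gamma.$$

*Proof.* **Step 1: a parametrization.** Put $Y=\mathrm{Fr}\times\mathrm{Fr}\times\mathrm{GL}(D)$. Define $U:Y\to\mathrm{Gr}(m,N)$ by
$$U(p,q,M)=\{(\phi_p(x),\phi_q(Mx)):x\in D\}.$$
A general $m$-dimensional subspace of $S\oplus S$ is the graph of an isomorphism between two general $m$-dimensional subspaces of $S$. So $U$ is dominant by Lemma 5.

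Consider the following transformations of $(p,q,M)\in Y$:
$$
\begin{aligned}
(s,t)\in\mathbb G_m^2&:\quad (sp,\ tq,\ s^2t^{-2}M),\\
(\alpha,\beta)\in\mathfrak S_4^2&:\quad(\alpha p,\ \beta q,\ \beta M\alpha^{-1}),\\
g\in\mathrm{SL}_3&:\quad(gp,\ g^{-\mathsf T}q,\ M),\\
\sigma&:\quad(q,\ p,\ M^{-1}).
\end{aligned}
$$
They define an action of $K\rtimes\Gamma$, where $K=\mathrm{SL}_3\times\mathbb G_m^2$. By Lemma 5 and (3), the fibres of $U$ are the orbits of the transformations in the first two lines. By (2) and (3), the last two lines lift the action of $H$. Lemma 1 gives
$$\mathrm{Gr}(m,N)/H\sim Y/(K\rtimes\Gamma). \tag{4}$$

**Step 2: invariants of $K$.** Put $\varepsilon=m-3\in\{1,-1\}$, and define
$$\widehat M=\left(\frac{\delta(p)^2}{\delta(q)^2\det M}\right)^{\varepsilon}M.$$
This is invariant under $\mathrm{SL}_3$. Under $(s,t)$, the matrix $M$ is multiplied by $\nu=s^2t^{-2}$, and the fraction is multiplied by $\nu^{3-m}=\nu^{-\varepsilon}$. So $\widehat M$ is invariant under $K$. We obtain a $K$-invariant morphism
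$$\Psi:Y\to\mathbb P(Z)\times\mathrm{GL}(D),\qquad \Psi(p,q,M)=([p^{\mathsf T}q],\widehat M).$$
For fixed $p,q$ and a nonzero scalar $c$,
$$\widehat{cM}=c^{1-m\varepsilon}\widehat M=c^{-3\varepsilon}\widehat M. \tag{5}$$

**Step 3: $\Psi$ is dominant.** Fix a frame $p$. The map $p^{\mathsf T}:k^3\to R$ is an isomorphism, so every rank 3 matrix in $Z$ equals $p^{\mathsf T}q$ for a unique frame $q$. For fixed $p,q$, the map $M\mapsto\widehat M$ preserves each punctured line through the origin. By (5) it maps each such line onto itself, so it is surjective.

**Step 4: the fibres of $\Psi$ are $K$-orbits.** Suppose $\Psi(p,q,M)=\Psi(p',q',M')$. Since $\mathrm{GL}_3(\mathbb C)=\mathbb C^*\cdot\mathrm{SL}_3(\mathbb C)$, we can act by $K$ to arrange $p'=p$. Then $[p^{\mathsf T}q']=[p^{\mathsf T}q]$ forces $q'$ to be proportional to $q$. Acting by the second factor $\mathbb G_m$, we arrange $q'=q$.

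Now $\widehat{M'}=\widehat M$ implies $M'=\zeta M$ for a scalar $\zeta$, and (5) gives $\zeta^3=1$. The element
$$(g,s,t)=(\zeta^{-1}I,\ \zeta,\ \zeta^{-1})\in K$$
fixes $p$ and $q$, and sends $M$ to $\zeta^4M=M'$. This proves the claim.

**Step 5: the action of $\Gamma$.** The element $(\alpha,\beta)$ permutes the rows and columns of $p^{\mathsf T}q$. It fixes $\delta(p)^2$ and $\delta(q)^2$, and multiplies $\det M$ by $\operatorname{sgn}(\alpha)\operatorname{sgn}(\beta)$. It therefore acts by
$$\widehat M\mapsto\operatorname{sgn}(\alpha)\operatorname{sgn}(\beta)\,\beta\widehat M\alpha^{-1}.$$
The element $\sigma$ transposes $p^{\mathsf T}q$ and sends $\widehat M$ to $\widehat M^{-1}$.

Hence taking the graph of $\widehat M$ is a $\Gamma$-equivariant open embedding $\mathrm{GL}(D)\hookrightarrow\mathrm{Gr}(m,D'\oplus D')$. The proposition follows from (4), Steps 3 and 4, and Lemma 1. ∎

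## 5. Proof of Theorems A and B

The group $\mathfrak S_4$ acts faithfully on $\mathbb P(R)$, since it permutes the four points $(3:-1:-1:-1),\dots,(-1:-1:-1:3)$ in the standard way. So $\Gamma$ acts faithfully on
$$T=\mathbb P(R)\times\mathbb P(R).$$
By the Segre embedding $T\subset\mathbb P(Z)$, it also acts faithfully on $\mathbb P(Z)$.

Put $B=\mathbb P(Z)/\Gamma$, a variety of dimension 8. Propositions 4 and 6 and Lemma 2 give
$$\mathrm{Gr}(m+1,W)/G\sim B\times\mathbb A^{m^2}\qquad(m=2,4). \tag{6}$$

**Proposition 7.** *The variety $B\times\mathbb A^4$ is rational over $k$.*

*Proof.* We compute $Q=(\mathbb P(Z)\times T)/\Gamma$ in two ways.

First, Lemma 2 applied over $T$ gives $Q\sim (T/\Gamma)\times\mathbb A^8$. Let $c_2,c_3,c_4$ be the elementary symmetric functions on $R$. Then
$$k(R)^{\mathfrak S_4}=k(c_2,c_3,c_4),\qquad k(\mathbb P(R))^{\mathfrak S_4}=k(c_3^2/c_2^3,\ c_4/c_2^2). \tag{7}$$
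So $T/\Gamma$ is birational to the symmetric square of $\mathbb A^2$. Write $(s_1,s_2)$ and $(d_1,d_2)$ for the sum and difference of two points of $\mathbb A^2$. The symmetric square has function field $k(s_1,s_2,d_1^2,d_2/d_1)$. Hence $Q$ is rational.

Second, put $F=k(\mathbb P(Z))$ and $\Gamma_0=\mathfrak S_4\times\mathfrak S_4$. Apply Lemma 2 to $\Gamma_0$ acting on $\mathbb P(Z)$, with the representation $R$ of its first factor. This gives $\Gamma_0$-invariant functions $x_1,x_2$ generating, over $F$, the function field of the first factor of $T$.

Put $y_i=\sigma(x_i)$. Since $\Gamma_0$ is normal in $\Gamma$, the $y_i$ are also $\Gamma_0$-invariant. They generate the function field of the second factor over $F$. Thus
$$k(\mathbb P(Z)\times T)=F(x_1,x_2,y_1,y_2),$$
and $\Gamma$ permutes these four independent variables. Lemma 2, now applied to $\Gamma$ and this permutation representation, gives $Q\sim B\times\mathbb A^4$. ∎

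By (1), (6) and Proposition 7,
$$\mathcal M_9\sim B\times\mathbb A^{16}=(B\times\mathbb A^4)\times\mathbb A^{12}\sim\mathbb A^{24}.$$
This proves Theorem A. Similarly,
$$\mathrm{Gr}(3,W)/G\sim B\times\mathbb A^4\sim\mathbb A^{12},$$
which proves Theorem B. ∎

## 6. Pointed curves

For pointed curves we choose the secant space spanned by the marked points first, as in the parametrizations of [HK]. This reduces $G$ to an orthogonal group.

### 6.1. Quotients by $\mathrm{SO}_3$

Let $O=\{g\in\mathrm{SL}_3:gg^{\mathsf T}=I\}$. As a representation of $O$ we have $S=kI\oplus S_0$, where the space $S_0$ of traceless matrices is absolutely irreducible. Write $a^0$ for the traceless part of $a\in S$.

The map $c\mapsto\big(b\mapsto(bc+cb)^0\big)$ is nonzero and equivariant, so it embeds $S_0$ in $\operatorname{End}(S_0)$. Therefore
$$\operatorname{Hom}(S,S_0)\cong S_0\oplus\operatorname{End}(S_0)\ \text{ contains }\ S_0\oplus S_0. \tag{8}$$

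**Lemma 8.** *Let $\Lambda=S_0\oplus S_0\oplus\Lambda'$ be a representation of $O$.*

1. *The action is generically free, and $\Lambda/O$ is rational.*
2. *Suppose $\mathbb G_m$ acts linearly on the three summands, commuting with $O$, with weight $\pm1$ on the second. Then $\Lambda/(O\times\mathbb G_m)$ is rational.*

*Proof.* A complex symmetric matrix with distinct eigenvalues is $O$-conjugate to a diagonal matrix. The elements of $O$ that keep such a diagonal matrix diagonal form the group $O'$ of signed permutation matrices of determinant 1. By Lemma 1, we may replace the first summand by its diagonal subspace and $O$ by $O'$. This does not change generic stabilizers.

The group $O'$ has order 24. It acts on the three off-diagonal entries of the second summand by all permutations combined with an even number of sign changes. This identifies $O'$ with $\mathfrak S_4$, and the off-diagonal subspace with $R$.

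We are left with a representation $R\oplus\Lambda''$ of $\mathfrak S_4$, or of $\mathfrak S_4\times\mathbb G_m$ in case (2). In either case the group acts generically freely on $R$, with rational quotient by (7). Lemma 2 finishes the proof. ∎

### 6.2. Proof of Theorem C

For $1\le n\le9$, let $J_n$ be the variety of tuples $(x_1,\dots,x_n,L)$, where the $x_i\in X$ are linearly independent and $L\in\mathrm{Gr}(9,W)$ contains them. It is a Grassmann bundle over an open subset of $X^n$.

A canonical curve $C=X\cap\mathbb P(L)$ spans $\mathbb P(L)$. So the fibre of $J_n$ over a general $L$ is a dense open subset of $C^n$. A general curve of genus 9 has no nontrivial automorphism, so Mukai's theorem and Lemma 1 give
$$\mathcal M_{9,n}\sim J_n/G.$$

Write $y^\#$ for the adjugate of $y\in S$. Graphs of symmetric maps $E^*\to E$ and $E\to E^*$ give two charts of $X$:
$$(1:y:y^\#:\det y),\qquad(\det z:z^\#:z:1).$$
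The group $G$ is transitive on $X$ and on ordered pairs of transversal Lagrangians. The stabilizer $G_{f,e}$ of $([f],[e])$ consists of the classes of $(\lambda g,g^{-\mathsf T})$, with $g\in\mathrm{GL}_3$ and $\lambda\in\mathbb G_m$. It acts on the first chart by $y\mapsto\lambda gyg^{\mathsf T}$.

The matrix $I$ has a dense orbit under this action, with stabilizer $O$. The stabilizer of $[I]\in\mathbb P(S)$ is $O\times\mathbb G_m$, where $\lambda\in\mathbb G_m$ acts by
$$(u,a,b,v)\mapsto(u,\lambda a,\lambda^2b,\lambda^3v). \tag{9}$$

**The cases $3\le n\le9$.** Slice at $x_1=[f]$, $x_2=[e]$, $x_3=(1:I:I:1)$. The remaining group is $O$, and the remaining points are parametrized by an open subset of $S^{n-3}$. As a representation of $O$, we have $W=k^4\oplus S_0\oplus S_0$.

* Let $n=3$. Then $W/\langle x_1,x_2,x_3\rangle\cong S\oplus S_0$, so the slice is $\mathrm{Gr}(6,S\oplus S_0)$. It contains $\operatorname{Hom}(S,S_0)$ as an invariant open subset. Apply (8) and Lemma 8.

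* Let $n=4$, and let $y\in S$ be the coordinate of $x_4$. If $\operatorname{tr}y\ne\operatorname{tr}y^\#$, the four points project to a basis of $k^4$. Then $W/\langle x_1,\dots,x_4\rangle$ is equivariantly identified with $S_0\oplus S_0$. So the slice is equivariantly birational to $S\times\mathrm{Gr}(5,S_0\oplus S_0)$, and hence to $S\oplus\operatorname{End}(S_0)$. This representation contains two copies of $S_0$, so Lemma 8 applies.

* Let $5\le n\le9$. By Lemma 8, $O$ acts generically freely on $S^{n-3}$ with rational quotient. Over an open subset of $S^{n-3}$, the slice is the Grassmann bundle of $(9-n)$-dimensional subspaces of the $O$-linearized bundle $W/\langle x_1,\dots,x_n\rangle$. Apply Lemma 2.

**The case $n=2$.** Slice at $x_1=[f]$, $x_2=[e]$. Then $L/\langle f,e\rangle$ is a 7-dimensional subspace of $\{(a,b)\}=S\oplus S$. For general $L$ it surjects onto the $b$-summand, and the kernel is a line in the $a$-summand.

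This defines a $G_{f,e}$-equivariant map to $\mathbb P(S)$, which we slice at $[I]$. The fibre consists of the spaces
$$L=\{a^0=\theta(b)\},\qquad\theta\in\operatorname{Hom}(S,S_0).$$
The remaining group is $O\times\mathbb G_m$, and by (9) the factor $\mathbb G_m$ acts on $\theta$ with weight $-1$. Apply (8) and Lemma 8(2).

**The case $n=1$.** Slice at $x_1=[f]$. Its stabilizer is $S\rtimes G_{f,e}$, where $c\in S$ acts on the second chart by $z\mapsto z+c$. Put $b\times c=(b+c)^\#-b^\#-c^\#$, which is bilinear in $b$ and $c$. The action of $c$ on $W/kf$ is
$$(a,b,v)\mapsto(a+b\times c+vc^\#,\ b+vc,\ v). \tag{10}$$

For general $L$, the 8-dimensional space $L/kf$ surjects onto the 7-dimensional space $\{(b,v)\}$, and the kernel is a line in the $a$-summand. By (10), this defines an equivariant map to $\mathbb P(S)$, on which the normal subgroup $S$ acts trivially. Slice at $[I]$. The remaining group is $S\rtimes(O\times\mathbb G_m)$, and the fibre consists of the spaces
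$$L=\{a^0=\theta(b)+v\psi\},\qquad(\theta,\psi)\in\operatorname{Hom}(S,S_0)\oplus S_0.$$

By (10), the element $c\in S$ sends $\theta$ to $\theta+j(c)$, where $j(c)(b)=(b\times c)^0$. The map $j:S\to\operatorname{Hom}(S,S_0)$ is linear and $O$-equivariant. The identity $I\times c=\operatorname{tr}(c)I-c$ gives
$$j(c)(I)=-c^0,\qquad j(I)(b)=-b^0,$$
so $j$ is injective.

Choose an $O$-stable complement $\Theta$ to $j(S)$. Every $S$-orbit meets $\Theta\oplus S_0$ in exactly one point, and this subspace is stable under $O\times\mathbb G_m$. Lemma 1 gives
$$\mathcal M_{9,1}\sim(\Theta\oplus S_0)/(O\times\mathbb G_m).$$
By (9), the weights of $\mathbb G_m$ are $-1$ on $\Theta$ and $-2$ on $S_0$. Since $j(S)$ contains only one copy of $S_0$, statement (8) shows that $\Theta$ contains another. Lemma 8(2) applies, and Theorem C follows. ∎
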